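\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{\mathbb{R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\err}{{\mathcal E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Hexagonal bundles of lines]{Optimality of hexagonal bundles in the asymptotical location problem for lines and networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, among all families of straight lines in space with a given length per unit volume, parallel lines through the points of a triangular lattice minimize the average of every nondecreasing function of the distance to the family. No periodicity is assumed and the directions are arbitrary. In particular, the thinnest covering of $\R^3$ by congruent infinite circular cylinders has density $2\pi/\sqrt{27}$. The theorem holds for subspaces of codimension two in any dimension, and for branched networks in $\R^3$ with negligible curvature per unit volume. For such networks we find the exact asymptotic cost in the three-dimensional irrigation problem. We show that almost optimal networks crystallize locally into hexagonal bundles, and that a network built by successive extensions cannot remain almost optimal.
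\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

A planner who serves a region $\Omega\subset\R^d$ from a set $\Sigma$ may measure the quality of the service by
\[
F(\Sigma):=\int_\Omega\dist(x,\Sigma)^p\,d\nu(x),
\]
where $p>0$ and the probability measure $\nu$ describes the demand. In the \emph{location problem} $\Sigma$ consists of $n$ points. In the \emph{irrigation problem} of~\cite{BOS} it is a connected set of length $l$, such as a system of pipes or vessels. Brancolini, Buttazzo, Santambrogio and Stepanov~\cite{BBSS} compared, for points, the long-term planner who builds everything at once with the short-term planner who only extends what is already built. They proposed the same comparison for networks.

Such a comparison starts from the long-term optimum, which for large budgets is known only when $d\le2$. The present paper concerns networks in space. The natural candidate is a \emph{hexagonal bundle}, that is, a set congruent to $\Lambda\times\R^{d-2}$, where $\Lambda\subset\R^2$ is a lattice of equilateral triangles. Its \emph{density} is the number of points of $\Lambda$ per unit area. Among parallel lines its optimality is a planar theorem. It has to compete, however, with skew lines, twisted bundles, cubic grids and branched nets.

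We call \emph{network} a locally finite union of nondegenerate closed segments in $\R^3$, subdivided so that the segments meet only at common endpoints. If $t_1,\dots,t_m$ are the directions of the edges leaving a vertex $v$, we set
\[
\kappa(v):=\HH^2\big(\{n\in S^2: n\cdot t_i\le0\text{ for all }i\}\big),\qquad
\kappa_\Sigma(U):=\sum_{v\in U}\kappa(v),
\]
and call $\kappa_\Sigma$ the \emph{exposed curvature}. A free end contributes $2\pi$, and a turn by an angle $\beta$ contributes $2\beta$. A junction contributes nothing if the convex hull of the $t_i$ contains the origin. This includes crossings, T-junctions and regular tripods. As in Milnor's work~\cite{Mi}, $\kappa_\Sigma(\R^3)/4\pi$ is the mean number of local maxima of a linear function on $\Sigma$. We consider the following problem.

\begin{problem}\label{pb}
Minimize $F(\Sigma)$ over the connected networks $\Sigma\subset\Omega\subset\R^3$ with
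\[
\HH^1(\Sigma)\le l,\qquad \kappa_\Sigma(\R^3)\le k(l),
\]
where $k(l)\to\infty$ and $k(l)=o(l^{3/2})$ as $l\to\infty$.
\end{problem}

Neighboring branches of a good network are about $l^{-1/2}$ apart. The second constraint thus asks that, on average, a branch turn by a small angle over that distance. It does not limit the number of junctions of the kind just described. Bounds on the total turn also appear in the theory of principal curves~\cite{SK}. Following the scheme of~\cite{BBSS}, we ask three questions.
\begin{itemize}
\item[(A)] What is the exact asymptotic value of the optimal cost?
\item[(B)] What do almost optimal networks look like, globally and at the scale $l^{-1/2}$?
\item[(C)] Can a short-term planner keep up with the optimal cost?
\end{itemize}

Section~\ref{sec2} recalls what is known. Section~\ref{sec3} contains the main result, Theorem~\ref{main}: at a given density, the hexagonal bundle minimizes the average of every nondecreasing function of the distance. As a consequence we determine the thinnest covering of space by congruent cylinders. The proof rests on an explicit calibration, constructed in Section~\ref{sec4}. In Section~\ref{sec5} we study the case of equality and answer (A)--(C). The constant is that of the planar location problem, almost optimal networks are locally hexagonal bundles, and the answer to~(C) is negative. We do not know whether the curvature constraint can be removed; this is discussed in the last section.

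\section{The long-term problem}\label{sec2}

For points in the plane, the moment theorem of L.~Fejes T\'oth~\cite{FT} shows that regular hexagonal cells are asymptotically optimal for every nondecreasing function of the distance. It contains Kershner's theorem~\cite{Ke} on the thinnest covering by discs, and a stability version is proved in~\cite{Gr}. Let $E_\rho\subset\R^2$ be a regular hexagon of area $1/\rho$ centered at the origin. The constant of the planar location problem (see~\cite{BJR}) is then
\[
\theta_{2,p}:=\int_{E_1}|z|^p\,dz,\qquad \theta_{2,1}\approx0.3772 .
\]
For points in space the constant is unknown. See~\cite{BCR,AI} for recent results on lattices and on local crystallization.

For connected sets of length $l$, Mosconi and Tilli~\cite{MT} showed by $\Gamma$-convergence that the optimal cost is asymptotic to a multiple of $l^{-p/(d-1)}$, and they found the limit distribution of length. Their formula contains a constant depending on $d$ and $p$, which they computed for $d=2$.

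The closest earlier result for lines of arbitrary directions is due to A.~Bezdek and W.~Kuperberg~\cite{BK}: a packing of $\R^3$ by congruent infinite circular cylinders has density at most $\pi/\sqrt{12}$. Kusner~\cite{Ku} obtained a version for long finite cylinders. These proofs bound from below the area of each cross-section of a Voronoi cell, using the fact that the axes are separated. Separation is also assumed in the bounds of~\cite{BL} for partial coverings by balls. In our setting the lines may be arbitrarily close or may intersect, so no such bound on a single cross-section is available. To our knowledge neither the covering analogue of~\cite{BK} nor a moment theorem for lines was known.

Our argument descends from the Voronoi cells to their faces and then to their ridges, in the spirit of Rogers~\cite{Ro}. The faces are curved, so the descent is carried out with the divergence theorem instead of a dissection into simplices.

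\section{The moment theorem for lines and networks}\label{sec3}

By a \emph{configuration} we mean either a nonempty network in $\R^3$, or a nonempty locally finite union of affine subspaces of codimension two in $\R^d$, $d\ge2$. In the second case we set $\kappa_\Sigma:=0$. We write $|U|$ for the volume of $U$.

\begin{theorem}\label{main}
Let $Q_j\subset\R^d$ be cubes or balls whose diameters tend to infinity, let $\rho>0$, and let $\Sigma_j$ be configurations such that
\begin{equation}\label{hyp}
\limsup_j\frac{\HH^{d-2}(\Sigma_j\cap Q_j)}{|Q_j|}\le\rho,\qquad
\lim_j\frac{\kappa_{\Sigma_j}(Q_j)}{|Q_j|}=0 .
\end{equation}
Then, for every nondecreasing $\varphi\colon[0,\infty)\to[0,\infty)$,
\begin{equation}\label{moment}
\liminf_j\frac1{|Q_j|}\int_{Q_j}\varphi(\dist(x,\Sigma_j))\,dx\ \ge\ \rho\int_{E_\rho}\varphi(|z|)\,dz .
\end{equation}
Equality holds for a hexagonal bundle of density $\rho$.
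\end{theorem}

\begin{corollary}\label{cyl}
Every locally finite covering of $\R^d$ by congruent copies of the cylinder $B^2\times\R^{d-2}$, where $B^2$ is the unit disc, has lower density at least $2\pi/\sqrt{27}$. This value is attained.
\end{corollary}

\begin{proof}
Let $\Sigma$ be the union of the axes and $B_R$ the ball of radius $R$ about the origin. The volumes of the cylinders inside $B_R$ add up to at least $\pi\HH^{d-2}(\Sigma\cap B_{R-1})$. If the lower density were smaller than claimed, then~\eqref{hyp} would hold along a sequence of balls with some $\rho<2/\sqrt{27}$. The circumradius of $E_\rho$ is then larger than $1$, so~\eqref{moment} with $\varphi=1_{(1,\infty)}$ shows that some points are not covered. A hexagonal bundle of density $2/\sqrt{27}$ gives equality.
\end{proof}

To prove the theorem, fix a configuration $\Sigma$ and put
\[
\delta(x):=\dist(x,\Sigma),\qquad s:=\delta^2 .
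\]
The points of $\Sigma$ nearest to $x$ will be called its \emph{feet}. They are finite in number, and each is the orthogonal projection of $x$ on one of the subspaces, on the line of an edge, or on a vertex. Let $S$ be the set of points with at least two feet. Let $Z$ be the set of points having a vertex among their feet; it is empty for a union of subspaces.

These sets are locally semialgebraic. We can therefore divide $\overline S\setminus\Sigma$ into smooth strata of dimension at most $d-1$, on each of which the feet are the projections on fixed affine subspaces and their number is constant. Differentiating the equality of the distances shows that differences of feet are orthogonal to the stratum. The feet also lie on a sphere. Hence on the strata of dimension $d-1$ (\emph{faces}) there are exactly two feet $y_1,y_2$, and on those of dimension $d-2$ (\emph{ridges}) the feet lie on a circle. On a face we set
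\[
a:=\tfrac12|y_1-y_2|,\qquad \alpha:=a^2\le s .
\]
The stratification can be chosen so that the faces are $C^1$ up to the ridges. The divergence theorem then holds on each face, with no contribution from sets of dimension at most $d-3$ (see~\cite{Pa}).

Fix a cube or ball $Q$ of diameter $R\ge1$, and put
\begin{gather*}
L:=\HH^{d-2}(\Sigma\cap Q),\qquad \err:=R^{-1/2}(|Q|+L)+\kappa_\Sigma(Q),\\
\chi(x):=\min\big\{1,R^{-1/2}(\dist(x,\R^d\setminus Q)-4)_+\big\}.
\end{gather*}
Note that $|Q\setminus\{\chi=1\}|\le C\err$. Here and below, constants may depend on $d$ and on the auxiliary functions $W,G,D$, but not on $\Sigma$ or $Q$. The first lemma moves volume integrals to the faces.

\begin{lemma}\label{cells}
Let $W$ be a continuous piecewise affine function on $[0,\infty)$ vanishing on $[4,\infty)$. Then
\begin{equation}\label{cellid}
\int\chi W'(s)\,dx+\pi W(0)\int_\Sigma\chi\,d\HH^{d-2}=\int_S\chi\,\frac{aW(s)}{s}\,d\HH^{d-1}+O(\err).
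\end{equation}
Moreover, with $S':=S\cap\supp\chi\cap\{s\le2\}$,
\begin{equation}\label{facemass}
\int_{S'}\frac as\,d\HH^{d-1}\le C(L+\kappa_\Sigma(Q)),\qquad
\int_{S'\cap Z}\frac as\,d\HH^{d-1}\le2\kappa_\Sigma(Q).
\end{equation}
\end{lemma}

\begin{proof}
Off $S\cup\Sigma$ let $y(x)$ be the foot of $x$, and let $V:=W(s)(x-y)/2s$. Almost everywhere $\dv(x-y)=2+1_Z$. Across a face the normal component of $x-y$ jumps by $-2a$. Thus, in the sense of distributions,
\begin{equation}\label{divV}
\dv V=W'(s)+1_Z\frac{W(s)}{2s}+\pi W(0)\,\HH^{d-2}\llcorner\Sigma-\frac{aW(s)}s\,\HH^{d-1}\llcorner S .
\end{equation}
To justify the term on $\Sigma$, replace $W$ by $W\min\{1,s/\eta^2\}$ and use that $\eta^{-2}1_{\{\delta<\eta\}}$ tends weakly to $\pi\HH^{d-2}\llcorner\Sigma$ as $\eta\to0$. For $W\ge0$ the same limit shows, by monotone convergence, that $a/s$ is locally integrable on $S$.

Let $U$ be the set of points with $\delta\le2$ at distance at most $1$ from $\supp\chi$. Their feet lie in $Q$. If a vertex $v$ is a foot of $x$, the direction of $x-v$ belongs to the set defining $\kappa(v)$. Polar coordinates therefore give
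\[
\int_U\frac{dx}\delta\le4\pi L+2\kappa_\Sigma(Q),\qquad \int_{U\cap Z}\frac{dx}{s}\le2\kappa_\Sigma(Q).
\]
Since $|V|\le C/\delta$, testing~\eqref{divV} with $\chi$ gives~\eqref{cellid}. Testing it with $(1-\dist(\cdot,\supp\chi))_+$, for $W=(4-s)_+$, gives the first bound in~\eqref{facemass}.

For the second bound, consider the points of $S$ having a given vertex $v$ as a foot. Radial projection from $v$ to the unit sphere is injective on this set, since a point strictly between $x$ and a foot of $x$ has only one foot. Its Jacobian is $a/\delta^3$, and its image has area at most $\kappa(v)$. Summing over $v\in Q$ concludes the proof.
\end{proof}

The second lemma moves the integral from the faces to the ridges, where it has a sign.

\begin{lemma}\label{faces}
Let $W$ be as above. Let $G,D\ge0$ be continuous piecewise $C^1$ functions on $(0,\infty)$, vanishing for $s\ge2$, with $sG+s^2D$ bounded. Suppose that each $C^1$ piece of the function
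\begin{equation}\label{defb}
b(\alpha,s):=G(s)+D(s)\big(\tfrac34s-\max\{\alpha,\tfrac12s\}\big)
\end{equation}
satisfies
\begin{equation}\label{star}
b+2(s-\alpha)b_s+2\tau(b+\alpha b_\alpha)\le\frac{W(s)}s
\quad\text{for }0\le\alpha\le s,\ \ 0\le\tau\le1-\frac\alpha s .
\end{equation}
Then $\int_S\chi\,aW(s)s^{-1}\,d\HH^{d-1}\ge-C\err$.
\end{lemma}

\begin{proof}
On a face let
\[
X:=x-\tfrac12(y_1+y_2),\qquad N:=\frac{y_2-y_1}{2a},\qquad Y:=a\,b(\alpha,s)X .
\]
Then $N$ is a unit normal, $X$ is tangent, and $|X|^2=s-\alpha$. Note that $|b|\le C/s$.

{\sc Step 1.} We compute the tangential divergence of $Y$. Let $T_i$ be the differential of $y_i$, which is an orthogonal projection, and let $P:=I-\frac12(T_1+T_2)$ be the differential of $X$. Off $Z$ we have $\tr P=2$, while $\tr P\in[2,3]$ on $Z$. Since $T_i(x-y_i)=0$ and $x-y_i=X\pm aN$, we have $|T_iX|^2=\alpha|T_iN|^2$. Put
\[
\tau:=\tfrac12\big(|T_1N|^2+|T_2N|^2\big).
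\]
This number vanishes for parallel lines. In general $\tau\le1-\alpha/s$, because the component of $N$ along $x-y_i$ has length $a/\delta$. Now
\[
\dv_SX=\tr P-1+\tau,\qquad X\cdot\nabla s=2(s-\alpha),
\]
and $X\cdot\nabla|X|^2=2PX\cdot X=2(s-\alpha)-2\alpha\tau$. Hence $X\cdot\nabla\alpha=2\alpha\tau$, and
\[
\dv_SY=a\big[b+2(s-\alpha)b_s+2\tau(b+\alpha b_\alpha)+(\tr P-2)b\big].
\]
(On a set where two pieces of $b$ take the same value, their tangential gradients agree almost everywhere.) By~\eqref{star},
\begin{equation}\label{divY}
\dv_SY\le\frac{aW(s)}s+C\,\frac as\,1_{Z\cap\{s\le2\}}\qquad\text{a.e.\ on }S .
\end{equation}

{\sc Step 2.} We compute the total outward flux of $Y$ at a point $x$ of a ridge. The feet of $x$ are the vertices of a convex polygon $\Pi$, possibly degenerate, parallel to the normal plane of the ridge. It is inscribed in a circle of radius $r_0\le\delta(x)$.

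Each adjacent face meets the normal plane in an arc leaving $x$ in some unit direction $w$, and its outer conormal is $-w$. If $y'$ is a foot of $x'$ and $z$ is a foot of $x$, then $(x'-x)\cdot(y'-z)\ge0$. Hence, along the arc, the two feet tend to vertices of $\Pi$ that maximize the scalar product with $w$. If these limits coincide, then $a\to0$ and the face contributes nothing. Otherwise they are the endpoints of a side of $\Pi$ with outer normal $w$.

Conversely, let $[z,z']$ be a side with outer normal $w$. Consider the segment of points $x+tw+t'(z-z')$, $|t'|\le\eta t$, where first $\eta>0$ and then $t>0$ are small. All feet of its points are near $z$ or $z'$, and they are near $z'$ at one end and near $z$ at the other. Their scalar product with $z-z'$ is monotone in $t'$. So they pass from $z'$ to $z$ exactly once, and the side corresponds to exactly one face.

The total flux is therefore
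\begin{equation}\label{flux}
\sum_i a_ie_i\,b(a_i^2,s),
\end{equation}
where $2a_i$ are the side lengths and $e_i$ are the signed distances of the sides from the center of the circle, positive when the center is on the inner side. If $\Pi$ is a point or a segment, the sum vanishes.

{\sc Step 3.} We show that~\eqref{flux} is nonnegative. The two contributions of a diagonal cancel, so we may assume that $\Pi$ is a triangle, with angles $\beta_1\le\beta_2\le\beta_3$. Then $\alpha_i:=a_i^2=r_0^2\sin^2\beta_i$ and $2a_ie_i=r_0^2\sin2\beta_i$. Also $\sum\sin2\beta_i=4\prod\sin\beta_i>0$. In view of~\eqref{defb} it is enough to prove that
\begin{equation}\label{tri}
\sum_{i\in J}(4\alpha_i-2s)\sin2\beta_i\le s\sum_{i=1}^3\sin2\beta_i,\qquad J:=\{i:\alpha_i>s/2\}.
\end{equation}
This is clear if $J$ is empty. Three cases remain.

If $J=\{3\}$, we may assume $\beta_3<\pi/2$, since otherwise the left side is not positive. That side is then at most $2s\sin2\beta_3$, and
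\[
\sin2\beta_1+\sin2\beta_2-\sin2\beta_3=4\cos\beta_1\cos\beta_2\sin\beta_3\ge0 .
\]

If $J=\{2,3\}$, then $\beta_2,\beta_3\in(\pi/4,3\pi/4)$, so $\gamma:=\beta_3-\beta_2<\pi/2$ and $\sin2\beta_2+\sin2\beta_3=2\sin\beta_1\cos\gamma>0$. With this $J$ fixed, it therefore suffices to check~\eqref{tri} for $s=r_0^2$. It then reads
\[
2\sin2\beta_1\cos2\gamma\le\sin2\beta_1+2\sin\beta_1\cos\gamma,
\]
that is, $\cos\beta_1(4\cos^2\gamma-3)\le\cos\gamma$. This holds because $4t^2-3\le t$ on $[0,1]$.

If $J=\{1,2,3\}$, then~\eqref{tri} follows from $s\ge r_0^2$ and
\[
\sum(3-4\sin^2\beta_i)\sin2\beta_i=4\Big(1-8\prod\cos\beta_i\Big)\prod\sin\beta_i\ge0 .
\]

{\sc Step 4.} Multiply~\eqref{divY} by $\chi\min\{1,s/\eta^2\}$ and integrate over the faces. The ridge terms are nonnegative. The derivative of the second cutoff contributes at most $C\int_{S'\cap\{\delta<\eta\}}a/s$, which tends to zero with $\eta$. Hence
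\[
\int_S\chi\frac{aW(s)}s\ge-\int_{S'}|\nabla\chi||Y|-C\int_{S'\cap Z}\frac as .
\]
Since $|Y|\le Ca/s$ and $|\nabla\chi|\le R^{-1/2}$, the claim follows from~\eqref{facemass}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By scaling we take $\rho=1/(2\sqrt3)$, so that $E_\rho$ has inradius $1$ and circumradius $2/\sqrt3$. By the layer cake formula and Fatou's lemma it is enough to consider $\varphi=1_{(r,\infty)}$. Assumption~\eqref{hyp} gives $\err=o(|Q_j|)$.

For $r\ge2/\sqrt3$ there is nothing to prove. For $r\le1$, formula~\eqref{cellid} with $W=(r^2-s)_+$ gives $|Q\cap\{\delta\le r\}|\le\pi r^2L+C\err$, as required.

In the remaining case write $r=1/\cos\psi_0$ with $0<\psi_0<\pi/6$, and put
\begin{equation}\label{mult}
K:=1-\sqrt3\tan\psi_0,\qquad\lambda:=r^2\Big(1-\frac{6\psi_0}\pi\Big).
\end{equation}
Proposition~\ref{calib} below provides functions as in Lemma~\ref{faces}, with $W(0)=\lambda$ and $W'\le1_{(r^2,\infty)}-K$. The two lemmas then give
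\[
|Q\cap\{\delta>r\}|\ge K|Q|-\pi\lambda L-C\err .
\]
The part of $E_\rho$ within distance $r$ of the origin has area $6\tan\psi_0+(\pi-6\psi_0)r^2$. Thus the right side of~\eqref{moment} equals $K-\pi\lambda\rho$, which proves the inequality. Equality holds for the bundle because its Voronoi cells are congruent to $E_\rho\times\R^{d-2}$.
\end{proof}

\section{Construction of the calibration}\label{sec4}

On the faces of the hexagonal bundle of density $1/(2\sqrt3)$ one has $\alpha=1$, $\tau=0$ and $1\le s\le4/3$. Inequality~\eqref{star} has to be an equality there. This dictates the choice of $b$ for $1\le s\le4/3$, and we then extend it to the other values of $s$.

\begin{proposition}\label{calib}
Let $1<r<2/\sqrt3$ and let $K,\lambda$ be given by~\eqref{mult}. There are functions $W,G,D$ satisfying the assumptions of Lemma~\ref{faces}, with $W(0)=\lambda$ and $W'\le1_{(r^2,\infty)}-K$ almost everywhere.
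\end{proposition}

\begin{proof}
Set
\[
W(s):=\lambda-Ks+(s-r^2)_+\qquad\text{for }0\le s\le\tfrac43 .
\]
Let $W$ equal $W_1:=W(4/3)$ on $[4/3,2]$, be affine on $[2,4]$, and vanish afterwards. We shall see that $W_1>0$. Since $K<1$, this gives the required bound on $W'$. Write $h(s):=W(s)/s$.

We first reduce the range of $\alpha$. For $\alpha\le s/2$ we have $b=c(s):=G+sD/4\ge0$, and the left side of~\eqref{star} is at most $c+2(1-\alpha/s)(sc)'$. If $(sc)'\le0$, this is at most $c+(sc)'$. The latter is the left side of~\eqref{star} for the branch $\alpha\ge s/2$, evaluated at $\alpha=s/2$, $\tau=1/2$. As~\eqref{star} is affine in $\tau$, it suffices to check that
\begin{itemize}
\item[(i)] $G\ge0$, $D\ge0$ and $(sc)'\le0$;
\item[(ii)] inequality~\eqref{star} holds for $s/2\le\alpha\le s$, with $\tau=0$ and with $\tau=g$,
\end{itemize}
where $g:=1-\alpha/s\in[0,1/2]$. From now on $\alpha\ge s/2$.

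{\sc Case 1: $1\le s\le4/3$.} With $s_\xi:=1+\xi^2(s-1)$, define
\[
A(s):=\int_0^1h(s_\xi)\,d\xi,\qquad D(s):=-\int_0^1(1-\xi^2)h'(s_\xi)\,d\xi,
\]
and $G:=A+(1-3s/4)D$, so that $b=A-(\alpha-1)D$. Differentiating $\sqrt{s-1}\,A$ and $\sqrt{s-1}\,D$ gives
\begin{equation}\label{ode}
A+2(s-1)A'=h,\qquad D+2(s-1)D'=-2A' ,
\end{equation}
and consequently
\begin{equation}\label{slack}
b+2(s-\alpha)b_s=h+2D'(\alpha-1)^2 .
\end{equation}

Write $s=1/\cos^2\psi$ with $0\le\psi\le\pi/6$, and let
\[
M(t):=\lambda t-r^2(t-\psi_0)_+ .
\]
By~\eqref{mult}, $M$ is concave, vanishes at $0$ and $\pi/6$, and is positive in between. Its derivative at $t$ is the value of $W-sW'=-s^2h'$ at $s=1/\cos^2t$. The substitution $\xi\tan\psi=\tan t$ yields
\begin{align}
A\tan\psi&=M(\psi)-K\tan\psi+(\tan\psi-\tan\psi_0)_+,\label{fA}\\
D&=\frac{\cos\psi}{\sin^3\psi}\int_0^\psi M(t)\sin2t\,dt,\label{fD}\\
sA'-D&=-M(\psi)\cot\psi .\label{fS}
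\end{align}
In particular $A$ and $D$ are $C^1$, and $D>0$. From these formulas and~\eqref{ode} we get
\begin{equation}\label{ends}
A(1)=\lambda-K,\quad D(1)=\tfrac23\lambda,\quad A(\tfrac43)=0,\quad W_1=\tfrac23D(\tfrac43)>0 .
\end{equation}

We claim that
\begin{equation}\label{keys}
D'\le-\frac D{3s},\qquad A\le\Big(\frac23-\frac s2\Big)D .
\end{equation}
Substituting $\sin t=\zeta\sin\psi$ in~\eqref{fD}, we have
\[
D=2\int_0^1\zeta^2\,\frac{M(t)}t\,\frac{t\cos\psi}{\sin t}\,d\zeta .
\]
For fixed $\zeta$ the factor $M(t)/t$ is nonincreasing in $\psi$. Using $dt/d\psi=\tan t/\tan\psi$ and the elementary bound $\tan t/t\le1+\frac13\tan^2t$, we find
\[
\frac d{d\psi}\log\frac{t\cos\psi}{\sin t}=\Big(\frac{\tan t}t-1\Big)\cot\psi-\tan\psi\le-\frac23\tan\psi=-\frac13\,\frac{d\log s}{d\psi}.
\]
This proves the first inequality in~\eqref{keys}. By~\eqref{ode} it implies $A'\ge-D/2$. Hence $A(s)\le\frac12\int_s^{4/3}D$, and the second inequality follows because $D$ decreases.

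Let us check (i). By concavity, $M(t)\le M(\psi)/(1-6\psi/\pi)$ for $t\le\psi<\pi/6$. So~\eqref{fD} gives $(1-6\psi/\pi)D\le M(\psi)\cot\psi$. The function $\psi\cos^2\psi$ increases on $[0,\pi/6]$ up to the value $\pi/8$, which means that $6\psi/\pi\le3s/4$. Using $D'\le0$ and~\eqref{fS}, we get
\[
sG'\le sA'-\tfrac34sD=(1-\tfrac34s)D-M(\psi)\cot\psi\le0 .
\]
Since $G(4/3)=0$, we have $G\ge0$. Next, $c=A+(1-s/2)D$, so~\eqref{ode} and~\eqref{keys} give
\[
(sc)'=A+(1-\tfrac32s)D+s(2-\tfrac32s)D'\le\tfrac16D-\tfrac12D<0 .
\]

For $\tau=0$, condition (ii) follows from~\eqref{slack}. For $\tau=g$, note that $b+\alpha b_\alpha=A+(1-2\alpha)D$. By~\eqref{slack} and~\eqref{keys} it suffices to prove that
\begin{equation}\label{poly}
3(s-\alpha)\Big(\frac53-\frac s2-2\alpha\Big)\le(1-\alpha)^2 .
\end{equation}
We may assume $1/2\le\alpha<7/12$, since otherwise the left side is not positive. For such $\alpha$ and $s\ge1$, its derivative in $s$ is at most $3(\frac16-\frac5{24})<0$. At $s=1$, inequality~\eqref{poly} is equivalent to $\alpha\ge1/2$.

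{\sc Case 2: $0<s\le1$.} Put $D:=2\lambda/(3s)$ and $G:=h+\lambda/6$, so that
\[
b=\frac\lambda s-K+\frac{2\lambda}3\Big(1-\frac\alpha s\Big).
\]
By~\eqref{ends} these functions agree with those of Case~1 at $s=1$. As $G$ decreases, it is nonnegative. From~\eqref{ends} and~\eqref{keys} we get $\lambda-K\le\lambda/9$. In particular $sc=\lambda-(K-\lambda/3)s$ decreases, which gives (i). The left side of~\eqref{star} minus $h$ equals
\[
2\lambda g\Big(1-\frac1s-\frac{2g}3\Big)\quad\text{for }\tau=0,\qquad
2g\Big(\frac{1+2g}3\lambda-K\Big)\quad\text{for }\tau=g .
\]
Neither quantity is positive, which gives (ii).

{\sc Case 3: $s\ge4/3$.} Put $q_1:=2W_1/3$ and
\[
q(s):=q_1\big(1-3\log(3s/4)\big)_+,\qquad G:=0,\qquad D:=4q/s^2 .
\]
By~\eqref{ends} these functions agree with those of Case~1 at $s=4/3$. They vanish for $s\ge\frac43e^{1/3}$, hence for $s\ge2$. Condition (i) holds since $sc=q$. Moreover $b+\alpha b_\alpha=(3s/4-2\alpha)D\le0$, so only $\tau=0$ has to be considered. Where $q=0$ we just use $W\ge0$. Where $q>0$ we have $sq'=-3q_1$ and
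\[
s\big(b+2(s-\alpha)b_s\big)=q(-1+14g-16g^2)+6q_1g(1-4g).
\]
This expression is affine in $q\in[0,q_1]$. For $q=0$ it is at most $3q_1/8$. For $q=q_1$ it equals $q_1(-1+20g-40g^2)$, which is at most $3q_1/2$. So it never exceeds $W_1=W(s)$.
\end{proof}

\section{Crystallization and the three-dimensional irrigation problem}\label{sec5}

We first study equality in Theorem~\ref{main}. Let $\sigma_\rho$ be the law of $|z|$, for $z$ uniformly distributed in $E_\rho$. Given $\eta>0$, we say that $\Sigma$ is \emph{$(\eta,\rho)$-hexagonal at $x$} if there is a hexagonal bundle $\Sigma'$ of density $\rho$ such that
\[
|\dist(\cdot,\Sigma)-\dist(\cdot,\Sigma')|\le\eta\qquad\text{on }B(x,1/\eta).
\]
The direction of the bundle may depend on $x$.

\begin{theorem}\label{cryst}
Assume~\eqref{hyp}, and suppose that the law of $\dist(x,\Sigma_j)$, for $x$ uniformly distributed in $Q_j$, converges weakly to $\sigma_\rho$. Then, for every $\eta>0$, the proportion of the points of $Q_j$ at which $\Sigma_j$ is $(\eta,\rho)$-hexagonal tends to $1$.
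\end{theorem}

\begin{proof}
Take again $\rho=1/(2\sqrt3)$, and use the notation of Section~\ref{sec3} for $\Sigma_j$. Consider the measure
\[
m_j:=\frac{a(1-s)_+}s\,\HH^{d-1}\llcorner S+\big(1_{Z\cap\{\delta<1\}}+1_{\{\delta>2/\sqrt3\}}\big)\,dx .
\]
We have $\int\chi\,dm_j=o(|Q_j|)$. For the first term, use~\eqref{cellid} with $W=(1-s)_+$ and the fact that $\sigma_\rho([0,1])=\pi\rho$. The second term is bounded by $\kappa_{\Sigma_j}(Q_j)$, and the third is small by assumption.

Suppose that the conclusion fails. By Fubini's theorem we can find, along a subsequence, points $x_j$ at which $\Sigma_j$ is not $(\eta,\rho)$-hexagonal and such that $m_j(B(x_j,t))\to0$ for every $t$. We may assume that $\dist(x_j+\cdot,\Sigma_j)$ converges locally uniformly to the distance $\delta_\infty$ from a closed set $\Sigma_\infty$, and then $\delta_\infty\le2/\sqrt3$. It suffices to show that $\Sigma_\infty$ is a hexagonal bundle of density $\rho$.

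Put $u:=\delta_\infty^2/2$. Passing to the limit in
\[
\Delta(\delta^2/2)=2+1_Z-2a\,\HH^{d-1}\llcorner S
\]
gives $\Delta u=2$ in $\{\delta_\infty<1\}$, so $u$ is smooth there. The nearest point map $x-\nabla u(x)$ is thus a smooth retraction of this open set onto $\Sigma_\infty$. Hence $\Sigma_\infty$ is a submanifold of dimension $\tr(I-\nabla^2u)=d-2$. If $k_i$ are its principal curvatures in a normal direction, the same trace at distance $t$ along the normal equals $\sum_i(1-tk_i)^{-1}$. This is constant, so $\sum_i k_i^2=0$. The components of $\Sigma_\infty$ are therefore affine subspaces of codimension two. They are at distance at least $2$ from each other, since a shorter joining segment would retract to a path between them.

Suppose that $x$ has three feet $y_1,y_2,y_3$. Then
\[
12\le\sum_{i<i'}|y_i-y_{i'}|^2=3\sum_i|y_i-x|^2-\Big|\sum_i(y_i-x)\Big|^2\le12 .
\]
So the feet form an equilateral triangle of side $2$ centered at $x$, and there is no fourth foot. Each side realizes the distance between two subspaces. Hence all three subspaces are orthogonal to the plane of the triangle.

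Such a point exists. Indeed, take $y$ on a component $\Gamma$. The points having $y$ as a foot form a compact convex subset of the normal plane, with $y$ in its interior. Each point of its boundary curve has a foot on another component. If none had three feet, this second component $\Gamma'$ would be the same along the whole curve. But $\Gamma$ and $\Gamma'$ have a common normal direction, and on the ray from $y$ in that direction pointing away from $\Gamma'$, the component $\Gamma$ is always strictly nearer.

Starting from a point with three feet, move in the plane of the triangle towards the midpoint of $[y_1,y_2]$ and beyond. Since $\delta_\infty$ is bounded, a third foot appears again. By the above it is the reflection of $y_3$ in the line $y_1y_2$, and its subspace is parallel to the others. Repeating this step, we see that $\Sigma_\infty$ contains a hexagonal bundle of spacing $2$, which has density $\rho$. There is no room for any other component.
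\end{proof}

We can now answer questions (A) and (B). Let $\Omega\subset\R^3$ be a convex polytope and let $\nu=f\,dx$ be a probability measure on $\Omega$, with $f\in L^1(\Omega)$. Denote by $m(l)$ the infimum in Problem~\ref{pb}, and put
\[
\bar\rho:=\frac{f^{2/(2+p)}}{\int_\Omega f^{2/(2+p)}\,dx}.
\]

\begin{theorem}\label{irr}
The following assertions hold.
\begin{itemize}
\item[(A)] One has $\displaystyle\lim_{l\to\infty}l^{p/2}m(l)=\theta_{2,p}\|f\|_{2/(2+p)}$.
\item[(B)] Let $\Sigma_l$ be admissible networks with $F(\Sigma_l)/m(l)\to1$. Then $l^{-1}\HH^1\llcorner\Sigma_l$ converges weakly$^*$ to $\bar\rho\,dx$. Moreover, for every $\eta>0$,
\[
\nu\big(\{x:\sqrt l\,\Sigma_l\text{ is $(\eta,\bar\rho(x))$-hexagonal at }\sqrt l\,x\}\big)\to1 .
\]
\end{itemize}
\end{theorem}

\begin{proof}
The passage from constant to variable density follows the scheme of~\cite{BJR,MT}. Take admissible networks $\Sigma_l$ with $l\to\infty$. Along a subsequence, $l^{-1}\HH^1\llcorner\Sigma_l$ converges to a measure $\mu$ of mass at most one; let $\rho$ be the density of its absolutely continuous part. We may also assume that the functions $\sqrt l\,\dist(\cdot,\Sigma_l)$ generate a Young measure $(\omega_x)$ on $[0,\infty]$.

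For a closed cube $Q\subset\Omega$, the networks $\sqrt l\,\Sigma_l$ satisfy~\eqref{hyp} in the cubes $\sqrt l\,Q$, with any density larger than $\mu(Q)/|Q|$. This is where $k(l)=o(l^{3/2})$ is used. Apply Theorem~\ref{main} to a countable family of bounded continuous nondecreasing functions, and let $Q$ shrink to a Lebesgue point. We find that $\omega_x$ stochastically dominates $\sigma_{\rho(x)}$ for almost every $x$, where $\sigma_0$ is the unit mass at infinity. Together with H\"older's inequality this gives
\begin{equation}\label{liminf}
\begin{aligned}
\liminf l^{p/2}F(\Sigma_l)&\ge\int_\Omega\int t^p\,d\omega_x(t)\,d\nu(x)\\
&\ge\theta_{2,p}\int_\Omega\frac f{\rho^{p/2}}\,dx\ \ge\ \theta_{2,p}\|f\|_{2/(2+p)} .
\end{aligned}
\end{equation}

For the upper bound, cut $\Omega$ by a cubic grid into convex polytopes $\Omega_i$. Choose a function $\rho$ equal to a constant $\rho_i>0$ on each $\Omega_i$, with $\int_\Omega\rho<1$. For fine grids, $\int f\rho^{-p/2}$ can be made arbitrarily close to $\|f\|_{2/(2+p)}$. To see this, average $(1-2\varepsilon)\bar\rho+\varepsilon/|\Omega|$ over the cells and use dominated convergence.

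In $\Omega_i$ take the part of a hexagonal bundle of density $l\rho_i$. It lies in $O(\sqrt l)$ parallel planes. Add the boundaries of the sections of $\Omega_i$ by these planes, and the edges of $\Omega_i$. The union over $i$ is a connected network of length $l\int\rho+o(l)$. Each of its vertices is either a vertex of some $\Omega_i$ or interior to a segment contained in the network. So the exposed curvature stays bounded, and the network is admissible for large $l$. The rescaled distance $\sqrt l\,\delta$ is bounded, and away from the boundaries of the cells it is that of the bundles. Hence $l^{p/2}F$ tends to $\theta_{2,p}\int f\rho^{-p/2}$. This proves~(A).

In the situation of (B), all inequalities in~\eqref{liminf} are equalities. Thus $\mu=\bar\rho\,dx$, and $\omega_x=\sigma_{\bar\rho(x)}$ for $\nu$-almost every $x$. Suppose that the last assertion fails. Along a subsequence, the indicator functions of the exceptional sets converge weakly$^*$ to a function $\gamma$ which is positive on a set of positive $\nu$-measure. Choose $x_0$ in this set with $\bar\rho(x_0)>0$ and $\omega_{x_0}=\sigma_{\bar\rho(x_0)}$, and such that $x_0$ is a Lebesgue point of $\gamma$, of $\bar\rho$ and of $x\mapsto\omega_x$.

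Let $Q_l$ be cubes shrinking to $x_0$ slowly enough. Then Theorem~\ref{cryst} applies to $\sqrt l\,\Sigma_l$ in $\sqrt l\,Q_l$ with density $\bar\rho(x_0)$, while a fixed proportion of $Q_l$ is exceptional. But a set which is $(\eta/2,\bar\rho(x_0))$-hexagonal at a point is also $(\eta,\rho')$-hexagonal there for all $\rho'$ close to $\bar\rho(x_0)$. Since $x_0$ is a Lebesgue point of $\bar\rho$, this is a contradiction.
\end{proof}

The answer to question (C) does not depend on the rule by which the network is extended.

\begin{corollary}\label{short}
Let $\Sigma(l)$ be admissible for Problem~\ref{pb}, with $\Sigma(l)\subset\Sigma(l')$ whenever $l\le l'$. Then
\[
\limsup_{l\to\infty}F(\Sigma(l))/m(l)>1 .
\]
\end{corollary}

\begin{proof}
Otherwise Theorem~\ref{irr}(B) applies to both $\Sigma(l)$ and $\Sigma(2l)$. Choose points which are good for both networks, in a set where $\bar\rho$ is bounded and bounded away from zero. Dilating about these points by $\sqrt l$, we obtain in the limit a hexagonal bundle of some density $\rho$ contained in one of density $2\rho$. This is impossible, because the triangular lattice of spacing $1$ has no two points at distance $\sqrt2$.
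\end{proof}

\begin{remark}
The lower bound~\eqref{liminf} does not use connectedness. It also holds for finite unions of $C^2$ arcs of total length at most $l$, provided that the number of arcs and their total curvature are $o(l^{3/2})$. Indeed, inscribed polygons approximate the arcs uniformly and increase neither the length nor the total curvature~\cite{Mi}.
\end{remark}

\section{Concluding remarks and open problems}\label{lastsec}

We end with three questions which the results above leave open.

\bigskip
{\bf Question I}. Is the curvature constraint in Problem~\ref{pb} needed? Without it, for $p=1$, the constant of Mosconi and Tilli in $\R^3$ lies between $2/(3\sqrt\pi)\approx0.3761$, which comes from the volume of a round tube, and $\theta_{2,1}\approx0.3772$. By~\eqref{liminf}, networks achieving a constant smaller than $\theta_{2,1}$ must have exposed curvature at least of order $l^{3/2}$. They must therefore have turns or free ends at the scale of their own spacing. We expect that no such networks exist. A proof would have to account for bent competitors, such as the coaxial circles obtained by rotating half of a triangular lattice about an axis in its plane. Away from the axis their cross-sections are still regular hexagons, although their curvature is not zero.

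\bigskip
{\bf Question II}. For subspaces of codimension $m\ge3$, is a parallel family still optimal? A positive answer would reduce the problem to the location of points in $\R^m$, as Theorem~\ref{main} does for $m=2$.

\bigskip
{\bf Question III}. Corollary~\ref{short} gives no value for the loss of the short-term planner. It would be of interest to find the smallest possible loss, and to know whether the evolution by minimizing movements proposed in~\cite{BBSS} satisfies the curvature bound.

\end{document}
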